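\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Fact}{Fact}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LG}{{}^L G}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\Nilp}{\mathrm{Nilp}}
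\newcommand{\Shv}{\mathrm{Shv}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}

\title[Simple spectrum of Hitchin hamiltonians on real curves]
{Gaudin model in higher genus: simple spectrum of Hitchin hamiltonians on real curves and reality of Schottky opers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Quantum Hitchin hamiltonians are the higher genus counterpart of
Gaudin hamiltonians. Given a real curve of genus $g\ge2$ having real
points and a simply connected compact simple group $K$, they act on
the space $L^2(K^g)^K$. We prove that their joint spectrum is
discrete and simple, and that it consists exactly of the Schottky
opers for the Langlands dual group. This solves the spectral problem
of the analytic Langlands correspondence over $\rr$ for the compact
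real form, in all types and all genera $g\ge 2$. It follows that
every Schottky oper on such a curve is real, which is a higher genus
version of the Shapiro conjecture.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\fg$ be a simple complex Lie algebra. The Gaudin algebra
$\A(z_1,\dots,z_n)$ is a commutative subalgebra of
$U(\fg)^{\otimes n}$, produced in \cite{FFR} from the center of the
affine algebra at the critical level. It acts on the space
$(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n})^{\fg}$, and its
joint eigenvalues are opers on $\pp^1$ with trivial monodromy.
Chervov, Falqui and Rybnikov \cite{CFR} let the points $z_i$ collide
and deduced that the spectrum is generically simple on products of
symmetric powers of the vector representation of $gl_N$. The spectral
problem was solved completely by Mukhin, Tarasov and Varchenko for
$gl_N$ \cite{MTV1,MTV2}, and by Rybnikov \cite{Ry}, on the basis of
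\cite{FFRy}, for all $\fg$. For real $z_i$ the spectrum is simple and
consists of \emph{all} monodromy-free opers with the prescribed
singularities. In particular all these opers are real. For $gl_N$ the
last statement is the conjecture of B.~and M.~Shapiro: a rational
curve in a projective space with only real inflection points is real.

The Gaudin model is the genus zero case of the quantum Hitchin system
of Beilinson and Drinfeld \cite{BD}. For a curve $X$ of genus
$g\ge2$ this is a commutative algebra $\A$ of differential operators
on the moduli stack of $G$-bundles on $X$, and $\Spec\A$ is the space
of opers on $X$ for the Langlands dual group $\LG$. The spectral
problem for $\A$ is the subject of the analytic Langlands
correspondence. Over $\cc$ it was posed by Teschner \cite{Te} and by
Etingof, Frenkel and Kazhdan \cite{EFK1}. For real curves and real
forms of $G$ it was posed by Gaiotto and Witten \cite{GW} and in
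\cite{EFK3}. One expects a discrete spectrum, consisting of the opers
whose monodromy satisfies a topological condition. The Gaudin model
with real $z_i$ is the case of the real projective line and the
compact real form \cite{EFK3}. For results on $PGL_2$ in genus zero
see \cite{EFK1,EFK2,EFK3}. We do not know of an earlier determination
of the spectrum for a simple group of higher rank and a curve of
genus $g\ge 2$.

We solve the problem for the compact real form $K$ of any simply
connected simple group $G$ and any real curve of genus $g\ge2$ with
real points. Such a curve is a Riemann surface $X$ with an
antiholomorphic involution $\tau$, and $\Sigma=X/\tau$ is a surface
with boundary, orientable or not. Its fundamental group $\Gamma$ is
free of rank $g$. The real bundles are parameterized by
$\Hom(\Gamma,K)/K$, so the Hilbert space is
\begin{equation}\label{hilbert}
\HH=L^2(K^g)^K=\widehat{\bigoplus_{\lambda_1,\dots,\lambda_g}}
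\bigl(V_{\lambda_1}\otimes V_{\lambda_1}^*\otimes\dots\otimes
V_{\lambda_g}\otimes V_{\lambda_g}^*\bigr)^{\fg}.
\end{equation}
The summands are the state spaces of Gaudin models with $2g$ points,
which is what the Hitchin system becomes on a rational curve with $g$
nodes (cf.\ \cite{Ne}). For a smooth curve one has to work with the
whole infinite-dimensional space.

Call an oper on $X$ a \emph{Schottky oper} if its monodromy
$\pi_1(X)\to\LG$ factors through $\Gamma$. This takes the place of
the trivial monodromy condition in genus zero. Our main result
(Theorems~\ref{discrete} and~\ref{main}) is that \emph{$\HH$ has an
orthonormal basis of joint eigenfunctions of $\A$, the joint spectrum
is simple, and it consists exactly of the Schottky opers.} Moreover,
opers meet Schottky local systems transversally.

It follows that every Schottky oper is real (Theorem~\ref{reality}).
For $G=SL_n$ this says the following. Let $\Gamma\subset PGL_2(\rr)$
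be a Schottky group of rank at least two with domain of discontinuity
$\Omega\subset\pp^1$. Then every $\Gamma$-equivariant holomorphic
curve $\Omega\to\pp^{n-1}$ without inflection points is real up to a
projective transformation. Here the real limit set of $\Gamma$ plays
the part of the real inflection points in the Shapiro conjecture. It
also follows that opers with real monodromy are Zariski dense among
all opers on $X$, for every $G$. For $\LG=PGL_2$ opers with real
monodromy have been studied by classical methods, see \cite{Fa,Go}.

The proof uses two deep results, the Beilinson--Drinfeld theorem and
the geometric Langlands theorem \cite{GLC}. Taking the cohomology of
Hecke eigensheaves over the compact manifold $K^g$ gives a coherent
sheaf on the variety of local systems, whose fibers at opers are the
joint eigenspaces. A symmetry of Hecke modifications of real bundles
shows that this sheaf is supported on the Schottky locus, which is
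smooth and irreducible. Its generic rank can be read off from the
ground state of a second order elliptic operator, and so equals one.
Commutative algebra carries this to every other eigenvalue. The
passage from self-adjointness to reducedness is the idea of
\cite{MTV2,FFRy}. The collision of conjugate Hecke modifications at a
real point is a device of Nadler \cite{Na}, and our use of the
Auslander--Buchsbaum formula is parallel to that of Diamond \cite{Di}.

Here is the plan. Section~\ref{sect_prelim} states the results we
quote. Section~\ref{sect_real} describes the real bundles, and
section~\ref{sect_selfadj} proves that the spectrum is discrete. The
Schottky condition is derived in section~\ref{sect_hecke}, and the
coherent sheaf is studied in section~\ref{sect_periods}. The main
theorem and its consequences are proved in section~\ref{sect_simple}.

\section{Preliminaries}\label{sect_prelim}

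Throughout, $G$ is a simply connected simple complex group with Lie
algebra $\fg$ and Killing form $(\cdot,\cdot)$. We fix a maximal
compact subgroup $K$ with Lie algebra $\fk$, and write
$a\mapsto\bar a$ for the conjugation of $G$ which fixes $K$. The dual
group $\LG$ is adjoint. The curve $X$ is a compact Riemann surface of
genus $g\ge2$, and $d=(g-1)\dim G$.

\subsection{Opers and local systems.}
Let $\Loc$ be the (derived) stack of homomorphisms $\pi_1(X)\to\LG$
modulo conjugation. The irreducible homomorphisms with trivial
centralizer form an open substack $\Loc^\circ$, which is a smooth
variety of dimension $2d$.

An \emph{oper} is a holomorphic $\LG$-bundle with a connection and a
reduction to a Borel subgroup, such that in suitable local
trivializations of the reduction the connection is
$\partial_t+\sum_i f_i+b(t)$. Here the $f_i$ are the negative simple
root vectors and $b(t)$ lies in the Borel subalgebra.

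\begin{Fact}\label{opers}\cite[\S3.1]{BD}
Opers on $X$ form an affine space $\Op$ of dimension $d$. The
monodromy of an oper lies in $\Loc^\circ$, and the monodromy map
$\Op\to\Loc^\circ$ is a holomorphic immersion.
\end{Fact}

The last property expresses the fact that the Borel reduction of an
oper has no infinitesimal deformations inside the given bundle. We
use the same letter for an oper and for its local system.

\subsection{Quantum Hitchin hamiltonians.}
Let $\Bun$ be the stack of $G$-bundles on $X$. It is smooth and
connected, of dimension $d$, and its canonical bundle has a unique
square root $\omega^{1/2}$. Let $\D$ be the sheaf of differential
operators on $\omega^{1/2}$, and let $\A=H^0(\Bun,\D)$.

The cotangent space to $\Bun$ at $E$ is the space
$H^0(X,\ad E\otimes\Omega^1_X)$ of Higgs fields. Applying the basic
invariant polynomials to a Higgs field gives the \emph{Hitchin map}
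from $T^*\Bun$ to a vector space of dimension $d$. Its
scheme-theoretic zero fiber is the global nilpotent cone $\Nilp$.

\begin{Fact}\label{BD}
\begin{enumerate}
\item \cite{BD} The stack $T^*\Bun$ has dimension $2d$, the Hitchin
map is flat, and $\Nilp$ is Lagrangian.
\item \cite{BD} There is a canonical isomorphism $\A\simeq\cc[\Op]$,
and $\gr\A$ is the algebra of polynomials in the components of the
Hitchin map. The sheaf $\D$ is flat over $\A$. For $\sigma\in\Op$ one
has $\gr(\D\otimes_{\A}\cc_\sigma)=\OO_{\Nilp}$.
\item \cite{EFK1} Transposition of operators on half-forms defines an
involution $D\mapsto D^t$ of $\A$. It corresponds to the Chevalley
involution of $\Op$.
\end{enumerate}
\end{Fact}

\subsection{Hecke eigensheaves.}\label{subsect_eigen}
By a sheaf on $\Bun$ we mean a complex of sheaves of vector spaces in
the classical topology, with no finiteness condition. Let $V$ be the
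irreducible representation of $\LG$ with highest weight $\lambda$.
Consider the stack of quadruples $(x,E,E',\beta)$, where $x\in X$ and
$\beta:E\dashrightarrow E'$ is an isomorphism over $X\setminus x$ of
relative position at most $\lambda$. Put $p(x,E,E',\beta)=(x,E)$ and
$q(x,E,E',\beta)=E'$. The map $p$ is a locally trivial fibration whose
fiber is a projective Schubert variety. Let $\IC$ be the fiberwise
intersection complex. The \emph{Hecke functor} is
$$
H_V(F)=Rp_*(q^*F\otimes\IC).
$$

Let $A$ be a local Artinian $\cc$-algebra and let $s:\Spec A\to\Loc$.
It gives local systems $V_s$ of free $A$-modules on $X$. A
\emph{Hecke eigensheaf} with eigenvalue $s$ is a sheaf $F$ of
$A$-modules with isomorphisms $H_V(F)\simeq V_s\boxtimes_A F$
compatible with tensor products of representations.

\begin{Fact}\label{BDHecke}\cite[\S5]{BD}
The $D$-module $\omega^{-1/2}\otimes\D$, with its action of $\A$, is
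a Hecke eigenmodule whose eigenvalue is the universal family of opers.
\end{Fact}

For a local Artinian quotient $A$ of $\A$, let $F_A$ be the analytic
de Rham complex of the holonomic $D$-module
$\omega^{-1/2}\otimes\D\otimes_{\A}A$. On holonomic modules the de
Rham functor commutes with smooth pull-backs, external products and
proper direct images, hence with Hecke functors. So $F_A$ is a Hecke
eigensheaf, and its eigenvalue is the composition
$\Spec A\to\Op\to\Loc^\circ$. (All sheaves involved are perverse up
to a shift, so there are no higher compatibilities to check.) It
belongs to the category $\Shv_{\Nilp}(\Bun)$ of sheaves with singular
support in $\Nilp$.

By \cite{NY}, the Hecke functors extend to an action of
$\mathrm{QCoh}(\Loc)$ on $\Shv_{\Nilp}(\Bun)$. The next statement is
the geometric Langlands theorem, in the Betti form conjectured in
\cite{BN}.

\begin{Fact}\label{GLC}\cite{GLC}
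There is a $\mathrm{QCoh}(\Loc)$-linear equivalence
$$
\LL:\Shv_{\Nilp}(\Bun)\longrightarrow\mathrm{IndCoh}_{\Nilp}(\Loc).
$$
In particular:
\begin{enumerate}
\item $\LL$ takes compact objects to coherent complexes, and these
are perfect over $\Loc^\circ$.
\item For $s:\Spec A\to\Loc^\circ$, the Hecke eigensheaves in
$\Shv_{\Nilp}(\Bun)$ with eigenvalue $s$ are the sheaves
$\LL^{-1}(s_*N)$, where $N$ is a complex of $A$-modules. This
correspondence commutes with $\otimes_A^L\cc$.
\end{enumerate}
\end{Fact}

Conventions for Hecke functors differ by the Chevalley involution of
$\LG$. We compose $\LL$ with it if necessary.

\subsection{Schottky opers.}
From now on $\tau$ is an antiholomorphic involution of $X$ whose
fixed locus $X(\rr)$ is not empty. We fix a point $y\in X(\rr)$. The
quotient $\Sigma=X/\tau$ is a compact surface with boundary, of Euler
characteristic $1-g$, so $\Gamma=\pi_1(\Sigma,y)$ is free of rank
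$g$. Every loop at $y$ lifts to a loop in $X$, so
$\pi_1(X,y)\to\Gamma$ is onto.

A local system or an oper is called \emph{Schottky} if its monodromy
factors through $\Gamma$. Let $\Sch\subset\Loc^\circ$ be the locus of
Schottky local systems. It is the quotient of an open subset of
$(\LG)^g$ by a free action of $\LG$. Hence \emph{$\Sch$ is a smooth
irreducible closed subvariety of $\Loc^\circ$ of dimension $d$.}

\section{Real bundles and unitary connections}\label{sect_real}

A \emph{real bundle} is a holomorphic $G$-bundle $E$ on $X$ with an
antiholomorphic involution $\tilde\tau$ covering $\tau$, such that
$\tilde\tau(ea)=\tilde\tau(e)\bar a$ for $a\in G$ and $\tilde\tau$
has a fixed point over each point of $X(\rr)$. The last condition
says that the real form of $G$ is compact along every oval. The fixed
points form a reduction of $E$ to $K$ over $X(\rr)$. A \emph{framing}
of a real bundle is a fixed point over $y$.

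Put $M=\Hom(\Gamma,K)\simeq K^g$. A point $\rho\in M$ defines a flat
$K$-bundle on $\Sigma$. Pulling it back to $X$ and extending the
structure group to $G$, we get a framed real bundle $E_\rho$. When
$\Sigma$ is orientable, the next statement is a form of a theorem of
Donaldson \cite{Do}.

\begin{Proposition}\label{realbundles}
Every framed real bundle is isomorphic to $E_\rho$ for a unique
$\rho\in M$, and the isomorphism is unique.
\end{Proposition}

\begin{proof}
Holomorphic sections of flat unitary vector bundles on $X$ are flat.
Hence holomorphic isomorphisms between bundles with holonomy in $K$
are flat. This gives both uniqueness statements.

Let $E$ be a real bundle. The involution and the Killing form give a
holomorphic pairing between $\ad E$ and $\tau^*\overline{\ad E}$,
which over $X(\rr)$ is a definite hermitian form. So for a subbundle
$W\subset\ad E$ the induced map $W\to\tau^*\overline W{}^*$ is
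invertible over $X(\rr)$. Therefore $\deg W\le-\deg W$. If
$\deg W=0$, this map is invertible everywhere and $W$ is a direct
summand. Thus $\ad E$ is polystable, and by \cite{NS} it has a flat
unitary connection. The Lie bracket is holomorphic, hence flat. So
$E$ has a flat connection with relatively compact holonomy. By the
first paragraph, $\tilde\tau$ preserves this connection.

The flat reductions of $E$ to $K$ form a nonempty convex subset of
the symmetric space $E_y/K$, on which $\tilde\tau$ acts as an
isometric involution. Taking a midpoint, we find a
$\tilde\tau$-stable flat reduction $E_K$. Conjugation fixes only one
point of $G/K$, so over $X(\rr)$ the reduction $E_K$ consists of the
fixed points of $\tilde\tau$. Hence $E_K$ descends to a flat
$K$-bundle on $\Sigma$.
\end{proof}

Let $U$ be the moduli space of semistable $G$-bundles with a
trivialization of the fiber at $y$. Such objects have no
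automorphisms. The space $U$ is a complex manifold, and it is a
$G$-torsor over an open substack of $\Bun$. The operation
$E\mapsto\tau^*\bar E$ is an antiholomorphic involution of $\Bun$ and
of $U$, and it fixes every $E_\rho$.

\begin{Proposition}\label{totallyreal}
The map $\rho\mapsto E_\rho$ is a $K$-equivariant real-analytic
embedding of $M$ in $U$, and $TU|_M=TM\otimes_{\rr}\cc$.
\end{Proposition}

\begin{proof}
The map is injective, and it extends holomorphically to a
neighborhood of $M$ in $\Hom(\Gamma,G)$. We must show that the
differential of this extension at $\rho\in M$ is bijective. Let
$\fg_\rho$ be the adjoint local system. The stabilizers of $\rho$ and
of $E_\rho$ in $\fg$ coincide, since
$H^0(\Sigma,\fg_\rho)=H^0(X,\ad E_\rho)$. So it is enough to consider
the induced map on the normal spaces to the $G$-orbits,
$$
H^1(\Sigma,\fg_\rho)=H^1(X,\fg_\rho)^{\tau}\longrightarrow
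H^1(X,\ad E_\rho).
$$
Since $\fg_\rho$ is unitary, $H^1(X,\fg_\rho)=H^{1,0}\oplus H^{0,1}$,
and our map is the projection to $H^{0,1}$. The involution $\tau^*$
interchanges the two summands, so its invariants project bijectively
onto either of them.
\end{proof}

\section{Hitchin hamiltonians as self-adjoint operators}\label{sect_selfadj}

The pull-back of $\omega$ to $U$ is the canonical bundle of $U$.
Since $M$ is simply connected, Proposition~\ref{totallyreal}
identifies $\omega^{1/2}|_M$ with the bundle of complex
half-densities on $M$. Let $\E$ be the space of its real-analytic
sections. The Hilbert space $\HH$ of \eqref{hilbert} is the space of
its $K$-invariant square integrable sections.

Let $\D_U$ be the sheaf of differential operators on half-forms on
$U$. The pull-back of $\D$ to $U$ is $\D_U/\D_U\fg$, and an element
$D\in\A$ of order $k$ gives a $G$-invariant section of this quotient.
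The submanifold $M$ has a basis of Stein neighborhoods, so coherent
analytic sheaves have no higher cohomology on $M$. Hence $D$ lifts to
an operator of order at most $k$ on $M$ with real-analytic
coefficients. By averaging we can make the lift $K$-invariant. Its
action on $K$-invariant half-densities does not depend on the choice.
In this way $\A$ acts on the smooth vectors of $\HH$, preserving
$\E^K$.

The involution $E\mapsto\tau^*\bar E$ induces an antilinear
involution $D\mapsto\bar D$ of $\A$. For smooth invariant
half-densities $u,v$ we have
$$
\overline{Du}=\bar D\bar u,\qquad \int_M(Du)\,v=\int_M u\,(D^tv).
$$
For the second formula, note that the transpose of an invariant lift
of $D$ acts on $v$ as $D^t$ does over the dense open set where the
stabilizer in $K$ is the center, and so everywhere. Thus
$D^*=\bar D^t\in\A$ is the formal adjoint of $D$.

\begin{Lemma}\label{elliptic}
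There is an element $\Delta\in\A$ with $\Delta=\Delta^t=\bar\Delta$
which acts as the restriction of a $K$-invariant real symmetric
elliptic operator $\tilde\Delta$ of order two on $M$. This operator
has real-analytic coefficients and is bounded below.
\end{Lemma}

\begin{proof}
The covectors to $U$ at $E_\rho$ which annihilate the $G$-orbit are
the Higgs fields $\varphi$. They pair with tangent vectors,
represented by $(0,1)$-forms $\eta$, as $\int_X(\eta\wedge\varphi)$.
Tangent vectors to $M$ are those fixed by
$\eta\mapsto\tau^*\bar\eta$, and $\tau$ reverses orientation. So the
real covectors to $M$ which annihilate the $K$-orbit are the Higgs
fields with $\tau^*\bar\varphi=-\varphi$.

Choose a nowhere vanishing tangent field $\xi$ and a smooth positive
measure $ds$ on $X(\rr)$, and put
$$
h(\varphi)=\int_{X(\rr)}\bigl(\varphi(\xi),\varphi(\xi)\bigr)\,ds.
$$
This is a linear function of the quadratic differential
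$(\varphi,\varphi)$, so $h\in\gr\A$. If $\tau^*\bar\varphi=-\varphi$,
then $\varphi(\xi)$ takes values in $i\fk$, where the Killing form is
positive definite. A nonzero Higgs field has finitely many zeros, so
$h(\varphi)>0$ for all such $\varphi\ne0$.

Take $\Delta_0\in\A$ of order two with symbol $-h$, and put
$\Delta=\frac14(\Delta_0+\Delta_0^t+\bar\Delta_0+\bar\Delta_0^t)$.
Apply the same averaging to an invariant lift of $\Delta_0$. We get a
real symmetric operator whose symbol is definite on the covectors
annihilating the orbits. Now add $-c\sum_j e_j^2$, where the $e_j$
are the Lie derivatives along an orthonormal basis of $\fk$. This
does not change the action on invariants. Since $M$ is compact, the
sum is elliptic and bounded below for large $c>0$.
\end{proof}

For $\sigma\in\Op$ put
$\HH_\sigma=\{u\in\E^K\mid Du=D(\sigma)u\ \text{for all}\ D\in\A\}$.

\begin{Theorem}\label{discrete}
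The spaces $\HH_\sigma$ are finite-dimensional, and $\HH$ is their
orthogonal Hilbert sum. Every $D\in\A$ with $D=D^*$ is essentially
self-adjoint on $\E^K$. There is an oper $\sigma_0$ with
$\dim\HH_{\sigma_0}=1$.
\end{Theorem}

\begin{proof}
By Lemma~\ref{elliptic}, $\HH$ is the Hilbert sum of the eigenspaces
of $\Delta$. They are finite-dimensional and lie in $\E^K$. Each of
them is preserved by $\A$, which is commutative and closed under
taking adjoints. This gives the first assertion, and the second
follows from it.

A real symmetric elliptic operator of order two on a compact
connected manifold has a simple lowest eigenvalue with a positive
eigenfunction. For $\tilde\Delta$ this eigenfunction is $K$-invariant,
by uniqueness. It spans an eigenspace of $\Delta$ in $\HH$, and hence
one of the spaces $\HH_\sigma$.
\end{proof}

We also note that
\begin{equation}\label{transposed}
D^t\bar u=\overline{D^*u}=D(\sigma)\bar u\qquad
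\text{for }u\in\HH_\sigma .
\end{equation}
So the transposed action of $\A$ has the same eigenvalues, with the
same multiplicities.

\section{Hecke modifications and the Schottky condition}\label{sect_hecke}

The \emph{period} of a sheaf $F$ on $\Bun$ is the cohomology of its
pull-back to $M$,
$$
P(F)=R\Gamma(M,F|_M).
$$

\begin{Theorem}\label{schottky}
Let $F$ be a Hecke eigensheaf with eigenvalue $\sigma\in\Loc(\cc)$.
If $P(F)\ne0$, then $\sigma$ is a Schottky local system.
\end{Theorem}

\begin{proof}
Fix a faithful irreducible representation $V$ of $\LG$, with highest
weight $\lambda$. Let $Y$ be the space of triples $(x,\rho,\beta)$,
where $x\in X\setminus y$, $\rho\in M$, and
$\beta:E_\rho\dashrightarrow E$ is a modification at $x$ of relative
position at most $\lambda$. It is the pull-back of the fibration $p$
of section~\ref{subsect_eigen} to $(X\setminus y)\times M$. It is
proper over $X\setminus y$ and is stratified by relative position. We
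again write $q:Y\to\Bun$ for the map $(x,\rho,\beta)\mapsto E$.

\begin{Lemma}\label{involution}
There are a homeomorphism $\iota:Y\to Y$, which covers $\tau$ and
preserves each stratum, and an isomorphism $q\circ\iota\simeq q$ of
maps to the topological stack $\Bun(\cc)$. Over real points $x$ both
are the identity.
\end{Lemma}

\begin{proof}
Say that two points $(x,\rho,\beta:E_\rho\dashrightarrow E)$ and
$(\tau x,\rho',\beta':E_{\rho'}\dashrightarrow E')$ of $Y$ are
\emph{linked} if there is a meromorphic isomorphism
$u:E_\rho\dashrightarrow E_{\rho'}$ such that
\begin{enumerate}
\item[(a)] $u$ is regular outside $\{x,\tau x\}$ and preserves the
framings;
\item[(b)] $u$ preserves the $K$-reductions over $X(\rr)\setminus x$;
\item[(c)] $\beta'u\beta^{-1}$ extends to an isomorphism $E\to E'$
over $X$.
\end{enumerate}
This relation is symmetric. By the identity theorem, (b) means that
$u$ commutes with the involutions $\tilde\tau$. We claim that each
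point is linked to exactly one point, by a unique $u$.

Let $x$ be real. In a faithful representation of $G$, both $u$ and
$u^{-1}$ are bounded on $X(\rr)\setminus x$. So they have no pole at
$x$. By Proposition~\ref{realbundles}, $\rho'=\rho$ and $u=1$. Thus
the point is linked only to itself.

Let $x$ be non-real. By (c), $u$ is the modification $\beta$ at $x$.
By (b), it is then the conjugate modification $\tau^*\bar\beta$ at
$\tau x$. Performing these two modifications on $E_\rho$ gives a
framed real bundle, because nothing is changed over $X(\rr)$. By
Proposition~\ref{realbundles} it is uniquely isomorphic to a unique
$E_{\rho'}$. This determines $u$, and $\beta'$ has to undo the
modification at $\tau x$. The claim follows. For a coweight $\mu$,
conjugation takes the loop $t^\mu$ to $t^{-\mu}$, and inversion takes
it back to $t^\mu$. So $\beta$ and $\beta'$ have the same relative
position.

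We obtain an involution $\iota$ of the set $Y$ preserving the strata.
Let us show that $\iota(w)$ and $u$ depend continuously on $w\in Y$.
Let $w_n=(x_n,\rho_n,\beta_n)$ tend to $w=(x,\rho,\beta)$. Since $Y$
is proper over $X\setminus y$, we may assume that the points
$\iota(w_n)=(\tau x_n,\rho_n',\beta_n')$ tend to some $w'$. Choose a
faithful representation $W$ of $G$, and denote associated vector
bundles by subscripts. For a large $k$ independent of $n$, the linking
maps $u_n$ lie in the spaces
$$
H^0\bigl(X,\ W_{\rho_n}^*\otimes W_{\rho_n'}
(k\cdot x_n+k\cdot\tau x_n)\bigr).
$$
These are fibers of a vector bundle over $X\times M\times M$. Fix a
closed arc $I\subset X(\rr)\setminus x$. The supremum over $I$ is a
continuous norm on this bundle near the limit point, and the $u_n$ are
unitary over $I$. So a subsequence of the $u_n$ converges to some $u$.
The limit is an isomorphism of $G$-bundles outside $\{x,\tau x\}$ and
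satisfies (a) and (b). It maps the subsheaf
$W_E\subset W_\rho(k\cdot x)$ into $W_{E'}$, since this is a closed
condition. Both sheaves have degree zero, so (c) holds. Hence
$w'=\iota(w)$ and $u$ is the linking map. This proves continuity. The
isomorphisms in (c) give $q\circ\iota\simeq q$.
\end{proof}

Choose $i$ with $H^iP(F)\neq0$, and let $\V$ be the $i$-th direct
image of $q^*F\otimes\IC$ under $Y\to X\setminus y$. By proper base
change and the Hecke property, $\V$ is the local system
$V_\sigma\otimes H^iP(F)$.

The complex $\IC$ on $Y$ is obtained from the constant sheaf on the
open stratum by Deligne's construction, which uses only the
stratification. So Lemma~\ref{involution} gives an isomorphism
$\iota^*(q^*F\otimes\IC)\simeq q^*F\otimes\IC$ which is the identity
on the fibers over real points. It induces an isomorphism
$\theta:\tau^*\V\to\V$ which is the identity at real points. The
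automorphism $\theta\circ\tau^*\theta$ of $\V$ is the identity at a
real point, hence everywhere. Thus $\V$ is a $\tau$-equivariant local
system, and $\tau$ acts trivially on its stalks at the fixed points.
Therefore $\V$ descends to a local system on $\Sigma\setminus y$.

The map $\pi_1(X\setminus y)\to\pi_1(X)$ is onto, and
$\pi_1(\Sigma\setminus y)=\pi_1(\Sigma)$ because $y$ is a boundary
point. So the kernel of $\pi_1(X)\to\Gamma$ acts trivially on
$V_\sigma$. Since $V$ is faithful, $\sigma$ is a Schottky local
system.
\end{proof}

\section{Periods of Hecke eigensheaves}\label{sect_periods}

For $\sigma\in\Op$ let $\fm\subset\A$ be its maximal ideal, and put
$A_n=\A/\fm^n$. We compute $P(F_{A_n})$ in two ways and compare the
answers. We normalize the shift of $F_A$ so that on $U$ it is the
derived tensor product, over differential operators, of the sheaf of
holomorphic top forms with the pull-back of
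$\omega^{-1/2}\otimes\D\otimes_{\A}A$.

\begin{Proposition}\label{analytic}
We have $H^iP(F_{A_n})=0$ for $i>0$, and
$$
\dim H^0P(F_{A_n})=\dim\HH_\sigma,\qquad
\dim H^{-1}P(F_{A_n})=\dim\HH_\sigma\cdot\dim\fm^n/\fm^{n+1}.
$$
\end{Proposition}

\begin{proof}
Let $C$ be the period of the de Rham complex of
$\omega^{-1/2}\otimes\D$. It is a complex of $\A$-modules. The sheaf
$\D$ is flat over $\A$, and $A_n$ has a finite resolution by free
$\A$-modules of finite rank. Hence $P(F_{A_n})=C\otimes^L_{\A}A_n$.

Since $\dim T^*\Bun=2d$, the zero fiber of the moment map
$T^*U\to\fg^*$ is a complete intersection. So the Chevalley complex
$\D_U\otimes\Lambda^\bullet\fg$ is a resolution of $\D_U/\D_U\fg$.
The de Rham complex of $\omega^{-1/2}\otimes\D$ on $U$ is therefore
the chain complex of $\fg$ with coefficients in holomorphic
half-forms. These have no higher cohomology on $M$, so
$H^{-i}(C)=H_i(\fg,\E)$.

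Averaging over $K$ gives a decomposition $\E=\E^K\oplus\E'$. The
Casimir element is invertible on $\E'$. Indeed, its inverse is the
action of the Green function of the Laplacian on $K$, which is
integrable and so preserves analyticity. The Casimir element acts by
zero on homology, so $H_\bullet(\fg,\E')=0$. Since $H_1(\fg,\cc)=0$,
we get $H^0(C)=\E^K$ and $H^{-1}(C)=0$. Here $D\in\A$ acts on $\E^K$
from the right, that is, by $D^t$. Consequently
$$
H^{-i}P(F_{A_n})=\Tor_i^{\A}(\E^K,A_n)\qquad\text{for } i\le1 .
$$

By Lemma~\ref{elliptic} and analytic elliptic regularity, $\E^K$ is
the direct sum of the kernel and the image of $\Delta-\Delta(\sigma)$,
and this operator is invertible on its image. It is nilpotent on
$A_n$, so the image does not contribute to $\Tor$. The kernel is a
finite sum of one-dimensional $\A$-modules. By \eqref{transposed},
$\cc_\sigma$ occurs in it $\dim\HH_\sigma$ times, and the other
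summands do not contribute. It remains to note that
$\Tor_1^{\A}(\cc_\sigma,A_n)=\fm^n/\fm^{n+1}$.
\end{proof}

\begin{Lemma}\label{perfect}
Let $Z\subset U$ be a compact real-analytic submanifold. There is a
perfect complex $\N_Z$ on $\Loc^\circ$ such that
$$
R\Gamma\bigl(Z,\LL^{-1}(s_*N)|_Z\bigr)\simeq Ls^*\N_Z\otimes^L_AN
$$
for all local Artinian $A$, all $s:\Spec A\to\Loc^\circ$ and all
complexes of $A$-modules $N$.
\end{Lemma}

\begin{proof}
The pull-back of $\Nilp$ to $U$ is a conic analytic Lagrangian. So
there is a triangulation of $U$, with $Z$ a finite subcomplex, such
that all objects of $\Shv_{\Nilp}(\Bun)$ are locally constant on the
open simplices \cite[Chapter~VIII]{KS}. Then $R\Gamma(Z,F|_Z)$ is a
finite limit of stalks of $F$, indexed by the simplices of $Z$. The
stalk along a simplex is also the complex of sections over its open
star.

A bound on singular support is preserved by limits and colimits, and
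smooth pull-back commutes with both. Stalks commute with colimits,
and sections over an open set commute with limits. Hence the functor
$F\mapsto R\Gamma(Z,F|_Z)$ on $\Shv_{\Nilp}(\Bun)$ commutes with all
limits and colimits. By the adjoint functor theorem it is
$R\Hom(c_Z,-)$ for a compact object $c_Z$. By Fact~\ref{GLC}(1), the
restriction of $\LL(c_Z)$ to $\Loc^\circ$ is perfect. We let $\N_Z$
be its dual.
\end{proof}

\begin{Proposition}\label{spectral}
There are a perfect complex $\N$ on $\Loc^\circ$, supported in
$\Sch$, and an integer $m\ge1$, such that for all $\sigma\in\Op$ and
all $n$
$$
P(F_{A_n})\simeq(\N\otimes^L A_n)^{\oplus m}.
$$
\end{Proposition}

\begin{proof}
The derived fiber of $\N_M$ at $\sigma\in\Loc^\circ$ is the period of
the Hecke eigensheaf $\LL^{-1}(\cc_\sigma)$. By
Theorem~\ref{schottky}, $\N_M$ is supported in $\Sch$.

Let $\sigma\in\Op$. By Fact~\ref{GLC}(2), $F_{A_n}=\LL^{-1}(s_*N_n)$,
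where $s:\Spec A_n\to\Loc^\circ$ is the monodromy map and $N_n$ is a
complex of $A_n$-modules with $N_n\otimes^L_{A_n}\cc=N_1$. We claim
that $N_1=\cc^m[k]$, with $m\ge 1$ and $k$ independent of $\sigma$.

Since $\Nilp$ is Lagrangian, there is a point $b\in U$ near which the
bundles have no nonzero nilpotent Higgs fields. By Fact~\ref{BD}(2),
near $b$ the module $\D\otimes_{\A}\cc_\sigma$ is a vector bundle of
positive rank independent of $\sigma$. So the stalk of $F_{A_1}$ at
$b$ sits in one degree, and neither this degree nor its dimension
depends on $\sigma$. By Lemma~\ref{perfect}, this stalk is the tensor
product of $N_1$ with the derived fiber of $\N_{\{b\}}$ at $\sigma$.
Hence both factors are finite-dimensional and sit in one degree. It
follows that $\N_{\{b\}}$ is a shifted vector bundle near each oper.
As $\Op$ is connected, its rank and shift are constant along $\Op$.
This proves the claim.

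Since $A_n$ is local Artinian, $N_n\simeq A_n^m[k]$. We take
$\N=\N_M[k]$.
\end{proof}

Put $\Q=H^0(\N)$. This is a coherent sheaf on $\Loc^\circ$, supported
in $\Sch$. Let $\sigma\in\Op$, and let $R$ and $S$ be the completed
local rings of $\Loc^\circ$ and of $\Op$ at $\sigma$. By
Fact~\ref{opers}, $S=R/(x_1,\dots,x_d)$, where $x_1,\dots,x_d$ is
part of a regular system of parameters of $R$. Let $Q_\sigma$ be the
completed stalk of $\Q$ at $\sigma$.

\begin{Proposition}\label{local}
\begin{enumerate}
\item The module $Q_\sigma\otimes_RS$ is killed by the maximal ideal,
and $m\cdot\dim(Q_\sigma\otimes_RS)=\dim\HH_\sigma$.
\item If $Q_\sigma\neq0$, it is a Cohen--Macaulay module of dimension
$d$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We compare Propositions~\ref{analytic} and~\ref{spectral}. The case
$n=1$ and Nakayama's lemma show that near $\sigma$ the complex $\N$
has no cohomology in positive degrees. Put $\N_S=\N\otimes^LS$ and
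$T=H^0(\N_S)=Q_\sigma\otimes_RS$.

(1) We have $H^0(\N\otimes^LA_n)=T/\fm^nT$. So
$m\cdot\dim T/\fm^nT=\dim\HH_\sigma$ for all $n$. In particular
$\fm T=\fm^2T$, whence $\fm T=0$.

(2) There are surjections
$$
H^{-1}(\N_S\otimes^L_SA_n)\longrightarrow\Tor_1^S(T,A_n)
=T\otimes_{\cc}\fm^n/\fm^{n+1},
$$
compatible as $n$ varies. By (1) and Proposition~\ref{analytic} the
two sides have the same dimension, so these maps are bijective. The
transition maps on the right are zero. As $\N_S$ is a perfect complex
over the complete ring $S$,
$$
H^{-1}(\N_S)=\varprojlim H^{-1}(\N_S\otimes^L_SA_n)=0 .
$$
Now $\Tor_1^R(Q_\sigma,S)$ is a quotient of $H^{-1}(\N_S)$, so it
vanishes. It is the first Koszul homology of $x_1,\dots,x_d$ on
$Q_\sigma$. Hence this sequence is regular on $Q_\sigma$. The quotient
$T$ has finite length, and the assertion follows.
\end{proof}

\section{Simplicity of the joint spectrum and reality of Schottky opers}\label{sect_simple}

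\begin{Theorem}\label{main}
Let $G$ be a simply connected simple group, and let $X$ be a real
curve of genus $g\ge2$ with real points. Then $\dim\HH_\sigma=1$ if
$\sigma$ is a Schottky oper, and $\HH_\sigma=0$ otherwise. Thus the
joint spectrum of the quantum Hitchin hamiltonians in $L^2(K^g)^K$ is
simple and coincides with the set of Schottky opers. At every Schottky
oper, $\Op$ meets $\Sch$ transversally in $\Loc^\circ$.
\end{Theorem}

\begin{proof}
If $\sigma$ is not Schottky, then $Q_\sigma=0$, and $\HH_\sigma=0$ by
Proposition~\ref{local}(1).

Consider the oper $\sigma_0$ of Theorem~\ref{discrete}. By
Proposition~\ref{local}(1), $m=1$ and $Q_{\sigma_0}\otimes_RS=\cc$.
So $Q_{\sigma_0}\simeq R/J$ for an ideal $J$, and the maximal ideal of
$R/J$ is generated by $x_1,\dots,x_d$. By Proposition~\ref{local}(2)
the ring $R/J$ has dimension $d$. Hence it is regular, and $J$ is
prime. Since $\Q$ is supported in $\Sch$, the ideal $J$ contains the
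ideal of $\Sch$, which is a prime of the same height. So the two
ideals are equal, and $\Q\simeq\OO_{\Sch}$ in a Zariski neighborhood
of $\sigma_0$. The variety $\Sch$ is irreducible. Therefore the
support of $\Q$ is the whole of $\Sch$, and the stalk of $\Q$ at the
generic point of $\Sch$ is the field $\cc(\Sch)$.

Now let $\sigma$ be any Schottky oper. The stalk $\Q_\sigma$ is
nonzero, and it is Cohen--Macaulay of dimension $d$ by
Proposition~\ref{local}(2). So it has no embedded primes, and it embeds
in its localization $\cc(\Sch)$. In particular it is killed by the
ideal of $\Sch$. It is thus a maximal Cohen--Macaulay module of rank
one over the regular local ring $\OO_{\Sch,\sigma}$. By the
Auslander--Buchsbaum formula it is free. Hence
$$
Q_\sigma\otimes_RS\simeq\widehat{\OO}_{\Sch,\sigma}/(x_1,\dots,x_d).
$$
The right-hand side is the completed local ring of the intersection of
$\Op$ and $\Sch$. By Proposition~\ref{local}(1) it is killed by its
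maximal ideal, so it equals $\cc$. This gives $\dim\HH_\sigma=1$. It
also shows that the tangent spaces to $\Op$ and $\Sch$ meet in zero,
and they have complementary dimensions.
\end{proof}

The involution $\tau$ and the split real form $\LG(\rr)$ define a
real structure on $\Op$. We call its fixed points \emph{real opers}.

\begin{Theorem}\label{reality}
Every Schottky oper on $X$ is real, and its monodromy is conjugate to
a homomorphism into $\LG(\rr)$. The Schottky opers form a closed
discrete subset of $\Op$ which is Zariski dense.
\end{Theorem}

\begin{proof}
The isomorphism $\A\simeq\cc[\Op]$ is canonical, so it commutes with
complex conjugation of the curve and of the split group, and with
diagram automorphisms. Up to an inner automorphism, the compact
conjugation of $G$ is the product of the split conjugation and the
Chevalley involution. By Fact~\ref{BD}(3), the Chevalley involution
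cancels in $D^*=\bar D^t$. So $D\mapsto D^*$ corresponds to the real
structure on $\Op$. A Schottky oper $\sigma$ is an eigenvalue by
Theorem~\ref{main}. Therefore $D^*(\sigma)=\overline{D(\sigma)}$ for
all $D\in\A$, which means that $\sigma$ is real.

Opers have no automorphisms. So $\tau$ lifts to an antiholomorphic
involution of the Borel bundle of $\sigma$ which preserves the
connection. By Hilbert's Theorem~90 this lift has a fixed point over
$y$. In this frame the monodromy of a loop $\tau\gamma$ is the complex
conjugate of the monodromy of $\gamma$. The two loops have the same
image in $\Gamma$, so the monodromy lies in $\LG(\rr)$.

The set of Schottky opers is closed, and it is discrete by
transversality. Suppose that $D\in\A$ vanishes on it. Then $D^*$ kills
all joint eigenvectors, so $D$ kills all smooth invariant
half-densities. Over the open set where the stabilizer in $K$ is the
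center, these are arbitrary half-densities on $M/K$. By
Proposition~\ref{totallyreal}, $D$ vanishes on a nonempty open subset
of $\Bun(\cc)$. The Hitchin map is flat, hence open, so a nonzero
element of $\gr\A$ cannot vanish over such a subset. Thus $D=0$.
\end{proof}

\begin{Corollary}
Let $\Gamma\subset PGL_2(\rr)$ be a Schottky group of rank $g\ge2$,
with domain of discontinuity $\Omega\subset\pp^1$. Let
$f:\Omega\to\pp^{n-1}$ be a holomorphic curve whose Wronskian vanishes
nowhere, equivariant with respect to some homomorphism
$\Gamma\to PGL_n(\cc)$. Then, after a projective transformation,
$f(\bar z)=\overline{f(z)}$ for all $z\in\Omega$.
\end{Corollary}

\begin{proof}
Complex conjugation makes $X=\Omega/\Gamma$ a real curve with real
points. The quotient of $\Omega$ by conjugation is contractible, and
$\Gamma$ acts on it freely with quotient $\Sigma$. So
$\Gamma=\pi_1(\Sigma)$. The curve $f$ is the developing map of a
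$PGL_n$-oper on $X$ whose monodromy factors through $\Gamma$. By
Theorem~\ref{reality} for $G=SL_n$, this oper is real. Normalizing $f$
by a real frame at a real point of $\Omega$, we get the required
identity near this point, and hence on $\Omega$.
\end{proof}

\begin{Remark}
We have not treated curves with marked points carrying representations
of $G$. There the monodromy of an oper can be reducible, so one would
need to control the sheaf $\Q$ outside $\Loc^\circ$. The argument also
depends on the compactness of $M$, and does not apply as it stands to
noncompact real forms or to the problem over $\cc$.
\end{Remark}

\end{document}
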